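\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M_4^{even}}
\newcommand{\x}{{\tt x}}
\newcommand{\e}{{\tt e}}

\begin{document}

\title[Uniqueness of $4$-ended solutions]{Uniqueness and non-uniqueness of $4$-ended solutions to the Allen-Cahn equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $4$-ended solutions of $\Delta u-F'(u)=0$ in the plane, where $F$ is an even double well potential. Kowalczyk, Liu and Pacard proved that every angle between the ends occurs, and conjectured that the angle is a global coordinate on the moduli space. We prove this for the standard quartic potential: for each $\theta\in(0,\pi/2)$ there is exactly one $4$-ended solution of angle $\theta$, up to sign and rigid motions, and its bounded Jacobi fields all come from translations. We also show that the conjecture fails for some potentials which are uniformly as close as one wishes to the standard one. Finally, for every potential, a $4$-ended solution is determined up to sign by its asymptotic lines.
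\end{abstract}

\maketitle

\section{Introduction}

This paper concerns entire solutions of the Allen-Cahn equation
\begin{equation}\label{AC}
\Delta u-F'(u)=0\qquad\mbox{in }\R^2 .
\end{equation}
We call $F$ {\em admissible} if it is smooth, even and nonnegative, vanishes exactly at $\pm1$, and satisfies
\[
F''(1)>0,\qquad F''(0)<0,\qquad F'<0\quad\mbox{in }(0,1).
\]
The main example is the {\em standard potential}
\[
F_0(u):=\tfrac12(1-u^2)^2 ,
\]
for which a dilation turns (\ref{AC}) into $\Delta u+u-u^3=0$.

\medskip

Let $H$ be the odd solution of $H''=F'(H)$ with $H(\pm\infty)=\pm1$. For the standard potential, $H=\tanh$. Composing $H$ with the signed distance to a line gives a {\em heteroclinic solution} of (\ref{AC}). By the De Giorgi conjecture in dimension $2$ \cite{GG}, these are the only solutions with values in $(-1,1)$ which are strictly monotone in some direction.

\medskip

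The next simplest solutions are the {\em $4$-ended} ones, which approach a heteroclinic solution along each of four half lines. After a rigid motion, these half lines have directions $\pm\theta$ and $\pi\pm\theta$ for some $\theta\in(0,\pi/2)$. The main theorem of M. Kowalczyk, Y. Liu and F. Pacard in \cite{KLP1} is that every $\theta$ occurs. Our main result is that, for the standard potential, every $\theta$ occurs {\em exactly once}. We also show that this is false for general admissible potentials.

\section{The classification of $4$-ended solutions}

We first recall the setting of \cite{dPKP,KLP1}. Let $\lambda$ be a collection of four half lines with distinct directions, and let $u_\lambda$ be obtained by gluing the four corresponding heteroclinic solutions, with alternating signs, by a partition of unity. A solution $u$ of (\ref{AC}) is {\em $4$-ended} if $u-u_\lambda\in W^{2,2}(\R^2)$ for some $\lambda$. The topology on these solutions is that of the convergence of $\lambda$ and of $u-u_\lambda$ in $W^{2,2}(\R^2)$.

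\medskip

We write $\x=(x,y)$, and we call a function {\em even} if it is even in both $x$ and $y$. C. Gui \cite{Gui} proved that, after a rigid motion and a change of sign, every $4$-ended solution is even and satisfies
\begin{equation}\label{mono}
u_x<0\quad\mbox{for }x>0,\qquad u_y>0\quad\mbox{for }y>0 .
\end{equation}
In particular $|u|<1$, and the origin is the only critical point of $u$.

\begin{definition}
The set $\M$ consists of the even $4$-ended solutions which satisfy (\ref{mono}).
\end{definition}

The end of $u\in\M$ in the quadrant $Q:=\{x>0,\ y>0\}$ lies on a line $r\,\e^\perp+\R\,\e$, where $\e=(\cos\theta,\sin\theta)$, $\e^\perp=(-\sin\theta,\cos\theta)$ and $\theta\in(0,\pi/2)$. As in \cite{KLP1}, we set
\[
\mathcal F(u):=(\theta-\pi/4,r),\qquad \mathcal P(u):=\theta-\pi/4 .
\]
The involution $Ju(x,y):=-u(y,x)$ of $\M$ changes the sign of $\mathcal F$. In $\overline Q$ we use the coordinates
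\[
s:=\x\cdot\e^\perp-r,\qquad t:=\x\cdot\e ,
\]
and we note that $\min(\cos\theta,\sin\theta)\,|\x|\le t\le|\x|$ there. Let
\[
L:=-\Delta+F''(u),\qquad q(h):=\int_{\R^2}\big(|\nabla h|^2+F''(u)h^2\big).
\]
A {\em Jacobi field} is a solution of $L\phi=0$ in $\R^2$. The {\em index} of $u$ is the Morse index of $q$ on $C_c^\infty(\R^2)$. We will use the following known facts.

\begin{theorem}[\cite{dPKP,KLP1,KLP2}]\label{known}
Let $F$ be admissible.
\begin{itemize}
\item[(i)] For each $u\in\M$ there is $\beta>0$ such that $u-H(s)$ and its derivatives are $O(e^{-\beta|\x|})$ in $\overline Q$. The index of $u$ is finite.
\item[(ii)] The space $\M$ is a smooth manifold diffeomorphic to $\R$. The map $\mathcal F$ is an immersion, and $\mathcal P:\M\to(-\pi/4,\pi/4)$ is proper and onto.
\item[(iii)] Denote by a dot the derivative along a regular parameterization of $\M$. Then $\dot u$ is an even Jacobi field, $\dot u(0)\neq0$, and
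\begin{equation}\label{tangent}
\dot u+\dot\theta\,t\,H'(s)\quad\mbox{is bounded in }Q .
\end{equation}
\end{itemize}
\end{theorem}

The asymptotics in (i) are from \cite{dPKP} and the connectedness in (ii) is from \cite{KLP2}. The rest is from \cite{KLP1}, where (iii) is obtained in Section 6. By (iii), the value $u(0)$ is a global coordinate on $\M$. From now on, {\em the dot is the derivative with respect to $u(0)$}.

\medskip

The family $\M$ contains the saddle solution \cite{DFP}, which has the sign of $y^2-x^2$, and the solutions with nearly parallel ends of \cite{dPKPW}. It was conjectured in \cite{KLP1} that $\M$ is connected, that its image by $\mathcal F$ is embedded, and that $\mathcal P$ is a diffeomorphism. Connectedness was deduced in \cite{KLP2} from the uniqueness of solutions with $\theta$ sufficiently close to $0$ or $\pi/2$. A variational construction for each angle is given in \cite{GLW}. To our knowledge, uniqueness for all angles was known only for the elliptic sine-Gordon equation, where Y. Liu and J. Wei \cite{LW} obtained it from integrability. The nondegeneracy theorems of \cite{KL,KLP1} exclude {\em decaying} Jacobi fields, whereas by (\ref{tangent}) a critical point of $\mathcal P$ produces a Jacobi field which is only {\em bounded}.

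\medskip

We settle the two remaining parts of the conjecture.

\begin{theorem}[Uniqueness]\label{th:A}
Assume that $F=F_0$. Then
\[
\mathcal P:\M\longrightarrow(-\pi/4,\pi/4)
\]
is a diffeomorphism. Moreover, every $u\in\M$ has index one, and its bounded Jacobi fields are the linear combinations of $u_x$ and $u_y$.
\end{theorem}

For $F=F_0$, M. Schatzman \cite{Sch} proved that the saddle solution has index one, and we use this result. The index of $4$-ended solutions is also studied in \cite{GLW}, on which we do not rely.

\medskip

Some restriction on $F$ is necessary, even among the potentials considered in \cite{DFP}.

\begin{theorem}[Non-uniqueness]\label{th:B}
For every $\eta\in(0,1)$ there is an admissible potential $F$ such that
\[
|F-F_0|\le\eta,\qquad F=F_0\ \mbox{ outside }[-\eta,\eta],\qquad F'(u)/u\ \mbox{ is increasing in }(0,1),
\]
and such that every value close enough to $0$ is taken at least three times by $\mathcal P$. In particular, there is a $4$-ended solution with orthogonal ends which is not congruent to the saddle solution.
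\end{theorem}

Uniqueness holds for all potentials if the position of the ends is prescribed as well.

\begin{theorem}[Embeddedness]\label{th:C}
For every admissible $F$, the map $\mathcal F$ is a proper embedding of $\M$ in $(-\pi/4,\pi/4)\times\R$.
\end{theorem}

The paper is organized as follows. Section 3 contains a lemma on nodal domains and an estimate for subsolutions. Section 4 is the core of the paper: for $F=F_0$, a solution of index one has no bounded even Jacobi field. In Section 5 we describe what happens when the index jumps, and we deduce Theorem~\ref{th:A}. In Section 6 we force such a jump by deforming the potential, which gives Theorem~\ref{th:B}. Theorem~\ref{th:C} is proved in Section 7.

\medskip

Several ideas come from surface theory. The $4$-ended solutions are analogues of Scherk's singly periodic minimal surfaces, whose conjugates are graphs over rhombi. C. Cos\'{\i}n and A. Ros \cite{CR} proved nondegeneracy results for minimal surfaces by transferring Jacobi fields to a conjugate graph. Here the role of the conjugate is played by a spacelike surface in Minkowski space. We build it from the potential of the stress-energy tensor, which was used for instance in \cite{Smy,Wang}. The construction is similar in spirit to M. Traizet's correspondence for the one-phase problem \cite{Tra}. The nodal domain argument goes back to S.-Y. Cheng \cite{Cheng}, and the propagation of index one along a family was used by B. Daniel and P. Mira \cite{DM} for constant mean curvature spheres.

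\section{Nodal domains and subsolutions}

In this section $F$ is any admissible potential. We denote by $\zeta_R$ logarithmic cutoff functions: they have compact support, $0\le\zeta_R\le1$, $\zeta_R=1$ in $B_R$, and $\int|\nabla\zeta_R|^2\to0$ as $R\to\infty$.

\medskip

We recall the Liouville theorem of \cite{BCN2,GG}: if a Schr\"odinger operator in $\R^2$ annihilates a bounded function which changes sign, then its quadratic form takes negative values. Applying this to $u_x$, we see that every $u\in\M$ has index at least one.

Since the index is finite, it is the number of negative eigenvalues of $L$ in $L^2(\R^2)$, and $q\geq0$ on functions supported outside a large ball. By Agmon's estimate, a bounded solution of $Lf=\lambda f$ with $\lambda<0$ therefore decays exponentially. Such an $f$ is even. Indeed, by (\ref{mono}), $q\ge0$ in the half planes $\{x>0\}$ and $\{y>0\}$, so the parts of $f$ which are odd in $x$ or in $y$ vanish.

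\subsection{Jacobi fields of solutions of index one}

\begin{lemma}\label{nodal}
Assume that $u\in\M$ has index one, and let $\phi\not\equiv0$ be a Jacobi field which is bounded from above.
\begin{itemize}
\item[(i)] There is no point at which both $\phi$ and $\nabla\phi$ vanish.
\item[(ii)] If $\phi$ is bounded and even, then $\phi(0)\,\phi<0$ outside a compact set.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f_1>0$ be the first eigenfunction of $L$, normalized in $L^2$, and let $\lambda_1<0$ be its eigenvalue. The form $\tilde q(h):=q(h)+|\lambda_1|(\int hf_1)^2$ is nonnegative.

We claim that $\phi$ cannot have three nodal domains $\Omega_1,\Omega_2,\Omega_3$ and be bounded on the first two. Otherwise, choose $\tilde\phi=(c_1{\bf 1}_{\Omega_1}+c_2{\bf 1}_{\Omega_2})\phi\not\equiv0$ with $\int\tilde\phi f_1=0$. Since $q(\zeta_R\tilde\phi)=\int\tilde\phi^2|\nabla\zeta_R|^2$, we get $\tilde q(\zeta_R\tilde\phi)\to0$. The Cauchy-Schwarz inequality for $\tilde q$ then shows that $L\tilde\phi=0$ weakly. As $\tilde\phi=0$ in $\Omega_3$, this contradicts unique continuation.

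\medskip

Around a common zero of $\phi$ and $\nabla\phi$, the nodal set bounds at least four sectors with alternating signs \cite{Cheng}. By the claim, the positive sectors lie in a single nodal domain. Joining two of them, we obtain a Jordan curve in $\{\phi\geq0\}$ which separates two negative sectors. Hence there are two negative nodal domains, one of which is a bounded set. Together with the positive domain, they contradict the claim. This proves (i).

\medskip

If $\phi$ is bounded and even, then $\phi(0)\ne0$ by (i), say $\phi(0)>0$. Since $\int\phi f_1=0$, the function $\phi$ changes sign. By the claim, $\{\phi>0\}$ and $\{\phi<0\}$ are connected. The second set is symmetric, so it contains an arc in $\overline Q$ joining the two axes. The reflections of this arc form a loop around the origin. Hence $\{\phi>0\}$ is bounded, and by (i) its closure contains all the zeros of $\phi$.
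\end{proof}

\subsection{A uniform estimate for subsolutions}

We will need to let the potential vary.

\begin{definition}\label{conv}
Let $F_n$ and $F$ be admissible, and let $u_n$ and $u$ belong to the corresponding spaces $\M$. We write $(F_n,u_n)\to(F,u)$ if $F_n\to F$ in $C^\infty([-1,1])$, $u_n\to u$ locally uniformly, $(\theta_n,r_n)\to(\theta,r)$, and $u_n-H_n(s_n)\to0$ as $|\x|\to\infty$ in $\overline Q$, uniformly in $n$.
\end{definition}

By elliptic estimates, the last property extends to derivatives. When $F_n=F$, convergence in $\M$ implies convergence in this sense, because $W^{2,2}(\R^2)$ embeds in the space of continuous functions vanishing at infinity.

\begin{lemma}\label{barrier}
Assume that $(F_n,u_n)\to(F,u)$, and let $L_n:=-\Delta+F_n''(u_n)$. There are $R_0$ and $C$, independent of $n$, such that
\[
\sup_{\R^2}h\le C\sup_{B_{R_0}}h
\]
for every bounded, even, locally Lipschitz function $h\ge0$ with $L_nh\le0$ weakly in $\R^2$.
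\end{lemma}

\begin{proof}
We drop the index $n$, since all constants and limits below are uniform in $n$. We may assume that $\sup h=1$.

There are $\alpha,S>0$ such that $F''(u)\ge2\alpha^2$ at the points of $\overline Q$ where $|s|\ge S$. A distant point $\x$ of an axis is the center of a disc, of radius comparable to $|\x|$, in which this inequality holds. By the maximum principle there is $\gamma>0$ such that
\begin{equation}\label{axes}
h\le Ce^{-\gamma|\x|}\qquad\mbox{on the axes.}
\end{equation}

The Jacobi field $j:=u_y-u_x$ is nonnegative in $\overline Q$. Both $j-(\cos\theta+\sin\theta)H'(s)$ and $\partial_tj$ tend to $0$ at infinity in $\overline Q$. Fix $0<\mu<\min(\alpha,\gamma)$ and let
\[
b:=(2-e^{-\mu t})\,j+\epsilon\,e^{-\mu t}.
\]
Then
\begin{equation}\label{Lb}
Lb=e^{-\mu t}\big[\mu^2j-2\mu\,\partial_tj+\epsilon\,(F''(u)-\mu^2)\big].
\end{equation}
The bracket is at least $\epsilon\alpha^2-o(1)$ where $|s|\ge S$, and at least $\mu^2H'(S)-C\epsilon-o(1)$ where $|s|\le S$. We fix $\epsilon>0$ small and then $R_0$ large, so that $Lb>0$ in $Q\setminus B_{R_0}$. We have $\epsilon e^{-\mu|\x|}\le b\le C_1$ in $\overline Q$. By (\ref{axes}), increasing $R_0$, we may assume that $h\le b/(2C_1)$ on $\partial Q\setminus B_{R_0}$.

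If $h>b/(2C_1)$ at some point of $\overline Q\cap\partial B_{R_0}$, we are done. Otherwise $k:=(h-b/(2C_1))^+$ is a bounded subsolution in $Q\setminus B_{R_0}$ which vanishes on the boundary. Extending it by zero, we get
\[
\int\frac{Lb}{b}\,\zeta_R^2k^2\le q(\zeta_Rk)\le\int k^2|\nabla\zeta_R|^2\longrightarrow0 .
\]
Thus $k=0$. So $h\le1/2$ outside $B_{R_0}$, and $\sup_{B_{R_0}}h=1$.
\end{proof}

\section{Bounded Jacobi fields for the standard potential}

In this section $F=F_0$, and we prove the following result.

\begin{theorem}\label{key}
If $u\in\M$ has index one, then every bounded even Jacobi field vanishes identically.
\end{theorem}

To such a Jacobi field we associate a solution $\psi$ of a second linear equation $\mathcal L\psi=0$. The index assumption implies that $\psi>0$ and $\int F''(u)\psi\le0$. An explicit test function gives the opposite strict inequality.

\subsection{The conjugate surface}

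Set
\[
g:=1-u^2,\qquad z:=u-\tfrac13u^3,\qquad P:=F(u)-\tfrac12|\nabla u|^2,\qquad K:=\det\nabla^2u .
\]
We write $F',F''$ for $F'(u),F''(u)$, so that
\[
F'=-2ug,\qquad F''=6u^2-2,\qquad|\nabla u|^2=g^2-2P,\qquad\nabla z=g\nabla u .
\]
By Modica's inequality \cite{Mod} and its equality case \cite{CGS}, we have $P>0$, because $u$ is not one dimensional.

The cofactor matrix of $\nabla^2u$ is $A:=F'I-\nabla^2u$. It is divergence free and satisfies $A^2=F'A-KI$. Since $\nabla P=A\nabla u$, we get
\begin{equation}\label{Pid}
\Delta P=2K,\qquad\nabla^2u\,\nabla P=K\nabla u,\qquad|\nabla P|^2=F'\,\nabla u\cdot\nabla P-K|\nabla u|^2 .
\end{equation}
We also have
\begin{equation}\label{Dg}
\Delta g=F''g+4P .
\end{equation}

By (\ref{AC}), the rows of $PI+\nabla u\otimes\nabla u$ are curl free. Hence there is a unique map $p:\R^2\to\R^2$ with
\[
\partial_jp_i=P\,\delta_{ij}+u_iu_j,\qquad p(0)=0 ,
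\]
where $u_i:=\partial_iu$. By symmetry, $p_1=0$ on the $y$-axis and $p_2=0$ on the $x$-axis. We equip $\R^2\times\R$ with the product $\langle(p,z),(p',z')\rangle:=p\cdot p'-zz'$, and we define
\[
\psi_1:=g-\frac Pg=\frac g2+\frac{|\nabla u|^2}{2g},\qquad X:=(p,z),\qquad N:=(\nabla u,\psi_1).
\]
Using $g\psi_1=P+|\nabla u|^2$ and $\Delta p=\nabla\,{\rm div}\,p=2F'\nabla u$, one finds
\begin{equation}\label{surf}
\begin{gathered}
\langle\partial_iX,\partial_jX\rangle=P^2\delta_{ij},\qquad\langle\partial_iX,N\rangle=0,\\
\langle N,N\rangle=-P^2/g^2,\qquad\Delta X=-4ug\,N .
\end{gathered}
\end{equation}
So $X$ is a conformal spacelike immersion with unit normal $gN/P$.

\medskip

We introduce the operator
\begin{equation}\label{calL}
\mathcal L\psi:=\Delta\psi-F''\psi-\frac2P\,(\nabla P\cdot\nabla\psi-K\psi),
\end{equation}
which is symmetric for the measure $P^{-2}d\x$, and the function
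\[
\psi_0:=\big(\tfrac49-z^2-|p|^2\big)\,\psi_1+2z\;p\cdot\nabla u .
\]
Up to sign, $\psi_1$ and $\psi_0$ are the products of $N$ with two conformal vector fields of Minkowski space. This is why the second derivatives of $u$ cancel in the next lemma.

\begin{lemma}\label{ident}
We have $\mathcal Lu_x=\mathcal Lu_y=0$, and
\begin{align}
P^{-2}\mathcal L\psi_1&=\frac{4(1+3u^2)}{g^3},\label{L1}\\
P^{-2}\mathcal L\psi_0&=\frac{F''}9-\frac{4(1+u^2)|p|^2+2\,|g\nabla u+2up|^2}{g^3}.\label{L0}
\end{align}
\end{lemma}

\begin{proof}
The first assertion follows from (\ref{Pid}). We will repeatedly use the product rule
\[
\mathcal L(a\psi)=a\,\mathcal L\psi+\psi\,\Delta a+2P\,\nabla a\cdot\nabla(\psi/P).
\]
Let $E:=(4u\,\nabla u\cdot\nabla P+2Kg)/P$. From (\ref{Pid}) and (\ref{Dg}),
\[
\mathcal Lg=4P+E,\qquad\mathcal LP=-F''P+gE,\qquad
\Delta\frac1g=\frac{8u^2-F''}g-\frac{4(1+3u^2)P}{g^3}.
\]
Therefore
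\[
\mathcal L\psi_1=\mathcal Lg-\frac{\mathcal LP}g-P\,\Delta\frac1g
=\frac Pg\,(4g+2F''-8u^2)+\frac{4(1+3u^2)P^2}{g^3}.
\]
The first term on the right vanishes, and this is (\ref{L1}).

\medskip

Let $\psi_2:=\langle X,N\rangle$, so that $\psi_0=(\frac49-\langle X,X\rangle)\psi_1+2z\psi_2$. We sum over repeated indices. Differentiating $\langle\partial_iX,N/P\rangle=0$ gives $P\langle\partial_iX,\partial_i(N/P)\rangle=-\langle\Delta X,N\rangle$. Since $\mathcal LN=(0,\mathcal L\psi_1)$, it follows that
\[
\mathcal L\psi_2=-z\,\mathcal L\psi_1-\langle\Delta X,N\rangle=-z\,\mathcal L\psi_1-4uP^2/g .
\]
By (\ref{surf}) we also have
\[
\Delta z=-4ug\psi_1,\qquad\Delta\langle X,X\rangle=4P^2-8ug\psi_2,\qquad\partial_i(\psi_2/P)=\langle X,\partial_i(N/P)\rangle .
\]
When we apply the product rule to $\psi_0$, the terms in $\psi_1\psi_2$ cancel, and we are left with
\[
\mathcal L\psi_0=\big(\tfrac49-z^2-|p|^2\big)\mathcal L\psi_1-\frac{8uzP^2}g-4P^2\psi_1+4P\langle X,Z\rangle,
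\]
where
\[
Z:=\partial_iz\;\partial_i(N/P)-\partial_i(\psi_1/P)\,\partial_iX .
\]
The Weingarten equations read $\partial_i(gN/P)=S_{ij}\partial_jX$, where $S$ is symmetric because $X$ is conformal. Hence
\[
\partial_i(N/P)=\frac1g\,S_{ij}\,\partial_jX+\frac{2uu_i}{gP}\,N ,
\]
and the last component of this vector is $\partial_i(\psi_1/P)$. The contribution of $S$ to $Z$ is $g^{-1}S_{ij}(\partial_iz\,\partial_jX-\partial_jz\,\partial_iX)=0$. Since $u_i\partial_iX=(g\psi_1\nabla u,\,g|\nabla u|^2)$, we obtain
\[
Z=\frac{2u}{gP}\big(g|\nabla u|^2N-\psi_1\,u_i\partial_iX\big)=-\frac{2uP}{g^2}\,(\nabla u,0).
\]
Altogether,
\begin{align*}
P^{-2}\mathcal L\psi_0={}&\Big[\frac{4(1+3u^2)(\frac49-z^2)}{g^3}-\frac{8uz}g-2g\Big]\\
&-\frac{4(1+3u^2)|p|^2+8ug\;p\cdot\nabla u+2g^2|\nabla u|^2}{g^3}.
\end{align*}
Since $\frac49-z^2=\frac19g^2(4-u^2)$, the bracket is $(-2+8u^2-6u^4)/(9g)=F''/9$. Completing the square in the last term gives (\ref{L0}).
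\end{proof}

\begin{lemma}\label{infty}
As $|\x|\to\infty$,
\[
\liminf|p|>0,\qquad\liminf\frac{|\nabla u|}g>0,\qquad\liminf\frac{\psi_0}g\ge0 .
\]
\end{lemma}

\begin{proof}
By symmetry it is enough to work in $\overline Q$. Let $v:=\tanh^{-1}u$. Then $\nabla v=\nabla u/g$, and $|\nabla v|<1$ since $P>0$.

\medskip

{\bf Step 1.} We claim that
\begin{equation}\label{slopes}
\liminf_{s\to+\infty}v_y\ge\cos\theta,\qquad\liminf_{s\to-\infty}(-v_x)\ge\sin\theta .
\end{equation}
Fix $\kappa\in(0,\cos\theta)$ and $\alpha\in(2\cos\theta,2)$, and choose $\ell\in(0,1)$ such that $F''\ge\alpha^2$ where $u\ge\ell$. By (\ref{Dg}), the function $G:=\kappa g-u_y$ satisfies $LG=-4\kappa P<0$. Moreover $G=(\kappa-\cos\theta)H'(s)+o(1)$ at infinity in $\overline Q$.

Let $\Omega:=\{u>\ell,\ y>0\}\setminus\overline{B_R}$ with $R$ large. Then $G<0$ on $\partial\Omega\setminus\partial B_R$, and $\limsup G\le0$ at infinity in $\Omega$. Since $Le^{-\alpha|\x|}\ge0$ in $\Omega$, the maximum principle gives $G\le Ce^{-\alpha|\x|}$ in $\Omega$.

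On the other hand, $v$ is $1$-Lipschitz and is bounded on $\R^+\e$. So $|v|\le|\x|\cos\theta+C$ in $\overline Q\cap\{s\ge0\}$, and $g\ge e^{-2|v|}\ge c\,e^{-2|\x|\cos\theta}$ there. Hence $\kappa-v_y=G/g\le o(1)$ as $s\to+\infty$. This proves the first inequality in (\ref{slopes}). The second one is the first one for $Ju$.

\medskip

{\bf Step 2.} By Theorem~\ref{known}(i), the derivatives of $p-z\,\e^\perp$ decay exponentially in $\overline Q$. So this map has a limit at infinity. Evaluating its first component on the $y$-axis and its second component on the $x$-axis, we find
\[
p=\big((\tfrac23-z)\sin\theta,\ (\tfrac23+z)\cos\theta\big)+o(1).
\]
This gives $\liminf|p|>0$. It also gives $\frac49-z^2-|p|^2=-2z\,p\cdot\e^\perp+o(1)$, and hence
\[
\frac{\psi_0}g=2z\;p\cdot\Big(\nabla v-\frac{1+|\nabla v|^2}2\,\e^\perp\Big)+o(1).
\]
Consider a sequence tending to infinity in $\overline Q$. If $s$ stays bounded, then $\nabla v\to\e^\perp$ and $\psi_0/g\to0$. If $s\to+\infty$, then $2zp\to\frac{16}9(0,\cos\theta)$. If $s\to-\infty$, then $2zp\to\frac{16}9(-\sin\theta,0)$. In these two cases (\ref{slopes}) and $|\nabla v|<1$ give $\liminf\psi_0/g\geq0$. In all three cases $\liminf|\nabla v|\ge\min(\cos\theta,\sin\theta)$.
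\end{proof}

\subsection{The conjugate Jacobi field}

\begin{proof}[Proof of Theorem~\ref{key}]
Suppose that $\phi\not\equiv0$ is a bounded even Jacobi field. By Lemma~\ref{nodal}, we may assume that $\phi(0)<0$.

\medskip

{\bf Step 1. Definition of $\psi$.} We linearize the definition of $p$. Since $L\phi=0$, the rows of
\[
(F'\phi-\nabla u\cdot\nabla\phi)\,I+\nabla u\otimes\nabla\phi+\nabla\phi\otimes\nabla u
\]
are curl free. Subtracting the derivative of $\phi\nabla u$, we obtain a map $Y:\R^2\to\R^2$ such that
\begin{equation}\label{DY}
\partial_jY_i=\phi\,A_{ij}-(\nabla u\cdot\nabla\phi)\,\delta_{ij}+u_j\,\partial_i\phi,\qquad Y(0)=0 .
\end{equation}
By symmetry, $Y_1=0$ on the $y$-axis and $Y_2=0$ on the $x$-axis. We set
\[
\psi:=Y\cdot\nabla u-P\phi,\qquad
W:=K\phi-\nabla P\cdot\nabla\phi=\det\begin{pmatrix}\phi&u_x&u_y\\ \phi_x&u_{xx}&u_{xy}\\ \phi_y&u_{xy}&u_{yy}\end{pmatrix}.
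\]
From (\ref{DY}) we get $u_i\,\partial_jY_i=\phi\,\partial_jP$ and $u_{ij}\,\partial_jY_i=2K\phi-\nabla P\cdot\nabla\phi$. The first identity gives
\[
\nabla\psi=\nabla^2u\;Y-P\,\nabla\phi .
\]
Taking the divergence, and then the product with $\nabla P$, we find
\begin{equation}\label{psiW}
\Delta\psi-F''\psi=2W,\qquad\nabla P\cdot\nabla\psi-K\psi=PW .
\end{equation}
In particular, $\mathcal L\psi=0$.

\medskip

{\bf Step 2. The function $\psi/g$ decays exponentially.} We first recall why, for some $c\in\R$ and $\beta>0$,
\begin{equation}\label{phias}
\phi=c\,H'(s)+O(e^{-\beta|\x|})\qquad\mbox{in }\overline Q,
\end{equation}
with the same estimate for the gradient (compare \cite{dPKP}). The value of $\beta$ may decrease from line to line.

By the maximum principle, $\phi$ and $\nabla\phi$ decay exponentially in $|s|$. Multiply $\phi$ by a cutoff function of $s/t$ supported in a narrow cone around the end. For $t$ large, the resulting function $\tilde\phi(\cdot,t)$ is bounded in $L^2(ds)$, and
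\[
\big(-\partial_t^2-\partial_s^2+F''(H)\big)\tilde\phi=O(e^{-\beta t})\qquad\mbox{in }L^2(ds).
\]
Its component along $H'$ is bounded and has an exponentially small second derivative, so it converges exponentially fast. The operator $-\partial_s^2+F''(H)$ is coercive on the orthogonal complement of $H'$. Hence the squared norm $m(t)$ of the other component satisfies $m''\ge c_1m-Ce^{-\beta t}$ with $c_1>0$. Being bounded, $m$ decays exponentially. Elliptic estimates now give (\ref{phias}).

The right hand side of (\ref{DY}) vanishes when $u=H(s)$ and $\phi=cH'(s)$. So $Y$ converges exponentially fast to a constant in $\overline Q$, and the values on the axes show that this constant is $0$. The function $P$ also decays exponentially. Since $|\nabla u|\le g$ and $P\le g^2/2$,
\[
|\psi|/g\le|Y|+\sqrt{P}\,|\phi|\le Ce^{-\beta|\x|}.
\]
In particular $\psi\in L^1(\R^2)$.

\medskip

{\bf Step 3. The sign of $\psi$.} If $W$ vanished at some point, a nontrivial combination of $\phi,u_x,u_y$ would vanish there together with its gradient. These three bounded Jacobi fields are independent, since they have different parities. So Lemma~\ref{nodal}(i) shows that $W$ never vanishes.

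By (\ref{mono}) and Hopf's lemma, $u_{xx}(0)<0<u_{yy}(0)$, so that $K(0)<0$. Thus $W(0)=K(0)\phi(0)>0$, and $W>0$ everywhere. The first identity in (\ref{psiW}) gives $\Delta\psi\ge F''\psi$. Testing with dilates of a fixed cutoff function and using $\psi\in L^1$, we get
\begin{equation}\label{neg}
\int_{\R^2}F''\psi\le0 .
\end{equation}

Away from the origin, (\ref{Pid}) gives $\nabla P\cdot\nabla|\nabla u|=K|\nabla u|$. The second identity in (\ref{psiW}) can therefore be written as
\[
\nabla P\cdot\nabla\frac{\psi}{|\nabla u|}=\frac{PW}{|\nabla u|}>0 .
\]
So $\psi/|\nabla u|$ has no critical point in $\R^2\setminus\{0\}$. It tends to $+\infty$ at the origin, because $\psi(0)=-P(0)\phi(0)>0$. It tends to $0$ at infinity, by Step 2 and Lemma~\ref{infty}. If it were nonpositive somewhere, it would attain its minimum. Hence $\psi>0$ in $\R^2$.

\medskip

{\bf Step 4. Conclusion.} Let $\delta>0$ be so small that $\{|p|^2\le2\delta\}$ is compact, and let
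\[
\omega:=\frac{\psi_0+\delta\psi_1}{\psi}.
\]
Since $\psi_1\ge g/2$, Lemma~\ref{infty} and Step 2 show that $\omega\to+\infty$ at infinity. If $T$ is a regular value of $\omega$, the set $\{\omega<T\}$ is smooth and bounded. As $\mathcal L\psi=0$,
\[
\int_{\{\omega<T\}}\frac{\psi\,\mathcal L(\psi_0+\delta\psi_1)}{P^2}
=\int_{\{\omega<T\}}{\rm div}\Big(\frac{\psi^2}{P^2}\nabla\omega\Big)
=\int_{\{\omega=T\}}\frac{\psi^2}{P^2}\,|\nabla\omega|\ \ge0 .
\]
By Lemma~\ref{ident} and the inequality $1+3u^2\le2(1+u^2)$, this implies
\[
\int_{\{\omega<T\}}\frac{4(1+u^2)(|p|^2-2\delta)}{g^3}\,\psi\le\frac19\int_{\{\omega<T\}}F''\psi .
\]
The integrand on the left is positive outside a compact set. We let $T\to\infty$ and then $\delta\to0$. By monotone convergence on the left and (\ref{neg}) on the right,
\[
\int_{\R^2}\frac{4(1+u^2)|p|^2}{g^3}\,\psi\le0 .
\]
This is impossible, since $\psi>0$ and $p\not\equiv0$.
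\end{proof}

\section{Jumps of the Morse index}

The next result holds for general admissible potentials. Its first part is used for Theorem~\ref{th:A}, and its second part for Theorem~\ref{th:B}.

\begin{proposition}\label{jump}
Assume that $(F_n,u_n)\to(F,u)$, that $u$ has index one, and that every $u_n$ has index at least two. Then
\begin{itemize}
\item[(i)] $u$ has a bounded even Jacobi field $\Phi\not\equiv0$;
\item[(ii)] $\dot\theta<0$ at $u_n$ for infinitely many $n$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $f_n$ be a second eigenfunction of $L_n$, with eigenvalue $\lambda_n<0$ and $\sup|f_n|=1$. It is even and changes sign. Lemma~\ref{barrier} applies to $|f_n|$ and to $f_n^\pm$. So, along a subsequence, $\lambda_n\to\lambda\le0$ and $f_n$ converges locally uniformly to a bounded even function $\Phi\not\equiv0$ with $L\Phi=\lambda\Phi$.

If $\lambda<0$, then $\Phi$ is an eigenfunction of $L$. Since $u$ has index one, $\Phi$ has a strict sign, say $\Phi>0$. For $n$ large we then have $f_n^-=0$ in $B_{R_0}$, and hence $f_n^-\equiv0$ by Lemma~\ref{barrier}. This is a contradiction. So $\lambda=0$, which proves (i).

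\medskip

By Lemma~\ref{nodal}(ii), after changing signs if necessary, $\Phi(0)>0$ and $\Phi<0$ on $\partial B_R$ for some $R>R_0$. Suppose that $\dot\theta\ge0$ at $u_n$ for all large $n$. By (\ref{tangent}), $\dot u_n$ is bounded from above. Let $\phi_n:=\dot u_n/\sup\dot u_n$, so that $\sup\phi_n=1$ and $\phi_n(0)>0$.

The functions $1-\phi_n$ are nonnegative, are at most $1$ at the origin, and solve $L_n(1-\phi_n)=F_n''(u_n)$. By Harnack's inequality they are locally uniformly bounded. Along a further subsequence, $\phi_n$ converges to an even Jacobi field $\phi\le1$ of $u$, with $\phi(0)\ge0$. Lemma~\ref{barrier}, applied to $\phi_n^+$, shows that $\phi\not\equiv0$. Let $c:=\phi(0)/\Phi(0)$. The Jacobi field $\phi-c\,\Phi$ is bounded from above and vanishes with its gradient at the origin. By Lemma~\ref{nodal}(i), $\phi=c\,\Phi$, and so $c>0$.

For $n$ large, both $\phi_n$ and $f_n$ are therefore negative on $\partial B_R$. We apply Lemma~\ref{barrier} to $\phi_n^+$ and $f_n^+$ multiplied by the indicator function of $\R^2\setminus B_R$. It shows that $\phi_n\le0$ and $f_n\le0$ outside $B_R$. Hence
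\[
\int_{\R^2}\phi_nf_n\ge\int_{B_R}\phi_nf_n\longrightarrow c\int_{B_R}\Phi^2>0 .
\]
But $\phi_n$ grows at most linearly and $f_n$ decays exponentially, so $\lambda_n\int\phi_nf_n=\int f_n\,L_n\phi_n=0$. This contradiction proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}]
Consider the set of $u\in\M$ of index one. It contains the saddle solution by \cite{Sch}. It is closed, because the index is always at least one and having index at least two is an open condition. It is open by Proposition~\ref{jump}(i) and Theorem~\ref{key}. Since $\M$ is connected, every $u\in\M$ has index one.

By Theorem~\ref{key}, $\dot u$ is never bounded, so (\ref{tangent}) shows that $\dot\theta$ never vanishes. As $\M$ is diffeomorphic to $\R$ and $\mathcal P$ is onto, $\mathcal P$ is a diffeomorphism.

Finally, let $\phi$ be a bounded Jacobi field. Its even part vanishes, so $\phi(0)=0$. Since $\nabla u(0)=0$ and $\nabla^2u(0)$ is invertible, some combination $\phi-c_1u_x-c_2u_y$ vanishes at the origin with its gradient. It is identically zero by Lemma~\ref{nodal}(i).
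\end{proof}

\section{A potential for which uniqueness fails}

In this section we prove Theorem~\ref{th:B}. We add to $F_0$ a low and very narrow peak at $u=0$. This creates a second instability of the saddle solution, on a very small scale.

\medskip

Fix $\eta\in(0,1)$. Let $\Gamma$ be a smooth, convex, nonincreasing function on $[0,\infty)$, with $\Gamma(0)=1$ and $\Gamma=0$ on $[1,\infty)$. Set $G(v):=\Gamma(v^2)$, so that $G''(0)<0$. For $\epsilon\in(0,\eta)$ and $\tau\in[0,\eta]$, define
\[
F_{\epsilon,\tau}(u):=F_0(u)+\tau\,G(u/\epsilon).
\]
These potentials are admissible and have the three properties displayed in Theorem~\ref{th:B}. Let $U_{\epsilon,\tau}$ be the corresponding saddle solution \cite{DFP}. It belongs to $\M$, with $\theta=\pi/4$ and $r=0$ (see \cite{KLP1}). We write $U_0$ for the saddle solution of $F_0$.

\medskip

We use the uniqueness theorem of \cite{BCN1}: for an admissible potential, in a half plane or in the sector $\Sigma:=\{y>|x|\}$, equation (\ref{AC}) has at most one solution with values in $(0,1]$ which vanishes on the boundary. In $\Sigma$, the function $U_0$ is a subsolution for $F_{\epsilon,\tau}$ and $1$ is a supersolution. By uniqueness and symmetry,
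\begin{equation}\label{comp}
|U_{\epsilon,\tau}|\ge|U_0|\qquad\mbox{in }\R^2 .
\end{equation}

\begin{lemma}\label{cont}
For fixed $\epsilon$, if $\tau_n\to\tau$ then $(F_{\epsilon,\tau_n},U_{\epsilon,\tau_n})\to(F_{\epsilon,\tau},U_{\epsilon,\tau})$.
\end{lemma}

\begin{proof}
Local convergence follows from elliptic estimates, (\ref{comp}) and uniqueness in $\Sigma$. It remains to check the last condition in Definition~\ref{conv}. Where $|s|$ is large, both $U_{\epsilon,\tau_n}$ and $H_n(s)$ are uniformly close to the sign of $s$, by (\ref{comp}). Now translate these solutions along points of the diagonal tending to infinity. Any subsequential limit solves (\ref{AC}) for the limit potential. It is odd in $s$, and by (\ref{comp}) it is positive for $s>0$. By uniqueness in the half plane, it is the heteroclinic solution. This gives the uniform convergence where $s$ is bounded.
\end{proof}

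\begin{lemma}\label{two}
There is $\epsilon\in(0,\eta)$ such that $U_{\epsilon,\eta}$ has index at least two.
\end{lemma}

\begin{proof}
Write $U_\epsilon:=U_{\epsilon,\eta}$, and let $q_\epsilon$ be its quadratic form. Modica's inequality gives $|\nabla U_\epsilon|^2\le1+2\eta$. We find two negative directions with disjoint supports.

\medskip

{\bf Step 1. Near the origin.} The functions $V_\epsilon(\x):=U_\epsilon(\epsilon\x)/\epsilon$ are uniformly Lipschitz, vanish at the origin, and solve
\[
\Delta V_\epsilon=\eta\,G'(V_\epsilon)+\epsilon F_0'(\epsilon V_\epsilon).
\]
Along a sequence $\epsilon\to0$, they converge in $C^2_{loc}$ to an even solution $V$ of $\Delta V=\eta\,G'(V)$, with bounded gradient and $V(0)=0$.

The quadratic form of $-\Delta+\eta\,G''(V)$ takes negative values. If $V\equiv0$, this holds because $G''(0)<0$. Otherwise $V_x$ or $V_y$ is a bounded element of the kernel which changes sign, and the Liouville theorem of Section 3 applies. Scaling back, we find $\rho>0$ such that, for small $\epsilon$ in our sequence, $q_\epsilon$ is negative on some function supported in $B_{\rho\epsilon}$.

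\medskip

{\bf Step 2. Away from the origin.} By (\ref{comp}), on any compact set which avoids the diagonals, $U_\epsilon$ solves the equation for $F_0$ once $\epsilon$ is small. The Lipschitz bound and uniqueness in $\Sigma$ then show that $U_\epsilon\to U_0$ locally uniformly, and smoothly away from the diagonals.

Let $j_\epsilon:=|\partial_xU_\epsilon|+|\partial_yU_\epsilon|$, including for $\epsilon=0$. This function is Lipschitz and positive away from the origin, and it solves the linearized equation away from the axes. For any Lipschitz function $h$ with compact support in $\R^2\setminus\{0\}$, an integration by parts gives
\[
q_\epsilon(hj_\epsilon)=\int_{\R^2}j_\epsilon^2|\nabla h|^2
-2\int_{\{x=0\}}h^2j_\epsilon\,|\partial_x^2U_\epsilon|\,dy
-2\int_{\{y=0\}}h^2j_\epsilon\,|\partial_y^2U_\epsilon|\,dx .
\]
The first integral converges as $\epsilon\to0$ by dominated convergence. The other two are taken over compact sets which avoid the diagonals. So $q_\epsilon(hj_\epsilon)\to q_0(hj_0)$.

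Since $U_0$ has index one and a point has zero capacity, $q_0$ is negative on some element of $C_c^\infty(\R^2\setminus\{0\})$. We write this element as $hj_0$. For small $\epsilon$ we have $q_\epsilon(hj_\epsilon)<0$, and the support of $h$ does not meet $B_{\rho\epsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
Fix $\epsilon$ as in Lemma~\ref{two}. The set of $\tau\in[0,\eta]$ for which $U_{\epsilon,\tau}$ has index at least two is relatively open. It contains $\eta$, and it does not contain $0$ by \cite{Sch}. Hence it contains a sequence converging to a value at which the index is one. By Lemma~\ref{cont} and Proposition~\ref{jump}(ii), there is $\tau$ such that, for $F:=F_{\epsilon,\tau}$, we have $\dot\theta<0$ at the saddle solution.

For this $F$, we regard $\mathcal P$ as a function of the coordinate $a=u(0)$. Because of the involution $J$, it is an odd function on a symmetric open interval, and we have just shown that $\mathcal P'(0)<0$. With $c_0:=\int_{-1}^1\sqrt{2F}$, the balancing formula \cite[Section 4]{KLP1} gives
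\[
c_0\cos\theta=\int_0^\infty\Big(\frac12u_y^2+F(u)\Big)(0,y)\,dy\ \ge\int_a^1\sqrt{2F}.
\]
So $a\to1$ when $\theta\to\pi/2$. Choose $a_1>0$ with $\mathcal P(a_1)<0$. Since $\mathcal P$ is onto, there is $a_2>a_1$ with $\mathcal P(a_2)>0$. Every value close enough to $0$ is then taken by $\mathcal P$ in each of the intervals $(-a_2,-a_1)$, $(-a_1,a_1)$ and $(a_1,a_2)$. A zero of $\mathcal P$ in $(a_1,a_2)$ is a solution with orthogonal ends which does not vanish at its critical point, so it is not congruent to the saddle solution.
\end{proof}

\section{A solution is determined by its ends}

In this section $F$ is any admissible potential, and we prove Theorem~\ref{th:C}. The argument is a nonlinear version of the nondegeneracy proof in \cite{KL,KLP1}.

\begin{proof}[Proof of Theorem~\ref{th:C}]
By Theorem~\ref{known}(ii), $\mathcal F$ is a proper immersion, so we only have to show that it is injective. Suppose that $u_1\ne u_2$ in $\M$ have the same $(\theta,r)$. The difference $d:=u_1-u_2$ is even and tends to $0$ at infinity. It solves $\hat Ld=0$, where $\hat L:=-\Delta+V$ and
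\[
V:=\int_0^1F''(u_2+\sigma d)\,d\sigma=F''(H(s))+O(e^{-\beta|\x|})\qquad\mbox{in }\overline Q .
\]

{\bf Step 1.} We show that no nodal domain $\Omega$ of $d$ lies in one of the half planes $\{\pm x>0\}$, $\{\pm y>0\}$. Using the symmetries, it is enough to exclude the case where $\Omega\subset\{y>0\}$ and $d>0$ in $\Omega$. For $a>0$, let
\[
d_a(x,y):=u_1(x,y)-u_2(x,y+a).
\]
By (\ref{mono}), $d_a<d$ in $\overline\Omega$. So $d_a<0$ on $\partial\Omega$, and $\limsup d_a\le0$ at infinity in $\Omega$.

Fix $a_0>0$ and let $a\ge a_0$. At a point of $\Omega$ where $d_a>0$, we have
\[
u_2(x,y)<u_2(x,y+a_0)\le u_2(x,y+a)<u_1(x,y).
\]
Far from the origin $d$ is small, while $u_2(x,y+a_0)-u_2(x,y)$ is bounded away from $0$ at any bounded distance from the ends. Hence there is $R$, depending only on $a_0$, such that if the point is outside $B_R$, these four numbers lie in an interval around $1$ or $-1$ where $F''>0$. Then $\Delta d_a>0$ at that point. Consequently, if $d_a$ is positive somewhere in $\Omega$, its maximum over $\overline\Omega$ is attained in $\Omega_R:=\overline\Omega\cap\overline{B_R}$.

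For $a$ large, $d_a<0$ in $\Omega_R$. If $d_{a_0}$ were positive somewhere in $\Omega$, there would be $a>a_0$ with $\max_{\Omega_R}d_a=0$. Then $d_a\le0$ in $\Omega$, with an interior zero, and $d_a<0$ on $\partial\Omega$. This contradicts the strong maximum principle. So $d_{a_0}\le0$ in $\Omega$. Letting $a_0\to0$ gives $d\le0$ in $\Omega$, which is absurd.

\medskip

{\bf Step 2.} We show that $d$ has a sign near infinity. By Step 1, each nodal domain meets both axes, and so it is symmetric. It therefore contains the origin or a Jordan curve around the origin. It follows that at most one nodal domain is unbounded.

Lemma~\ref{barrier} holds for $\hat L$, with the same proof: take $j:=H'(s)$ and $\mu<\beta$, so that $\hat Lj=O(e^{-\beta|\x|})$ is negligible in (\ref{Lb}). Applying it to $|d|\,{\bf 1}_\Omega$, we see that every bounded nodal domain $\Omega$ meets $B_{R_0}$. By the local structure of nodal sets, only finitely many nodal domains meet this disc. So $d$ does not change sign outside a large disc. Exchanging $u_1$ and $u_2$ if necessary, the strong maximum principle and unique continuation give $d>0$ near infinity.

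\medskip

{\bf Step 3.} We take $\mu$ and $\epsilon$ as in the proof of Lemma~\ref{barrier} for $\hat L$, with $\mu$ so small that $H'(s)=o(e^{-\mu t})$ on $\partial Q$. For $\kappa\in(0,1)$, let
\[
k:=(1-\kappa t+e^{-\mu t})\,H'(s)-\epsilon\,e^{-\mu t}.
\]
Then
\[
\hat Lk=-e^{-\mu t}\big[\mu^2H'(s)+\epsilon\,(V-\mu^2)\big]+O(|\x|\,e^{-\beta|\x|}).
\]
For some $R$ independent of $\kappa$, we thus have $\hat Lk<0$ and $d>0$ in $\overline Q\setminus B_R$, and $k<0$ on $\partial Q\setminus B_R$. Also $k<0$ where $\kappa t\ge2$. The quotient $k/d$ has no interior maximum in $Q\setminus\overline{B_R}$. Hence $k\le Cd$ in this set, where $C$ is determined by the values on $\partial B_R$ and does not depend on $\kappa$. We let $\kappa\to0$, and then $t\to\infty$ along $s=0$. This gives $H'(0)\le0$, a contradiction.
\end{proof}

\end{document}
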